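\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Update}{\textnormal{\textsc{Update}}}

\begin{document}

\title{Hypergraph Games with Local Degree Control:\\ A Proof of Beck's Neighborhood Conjecture in Its Exponential Form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Potential strategies for Maker--Breaker games weaken as the board
  grows, and pairing strategies need the degree to be at most linear in
  the edge size. Beck's Neighborhood Conjecture, in its exponential form,
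  asserts that there is a constant $c>1$ such that, for large $k$, Breaker
  wins on every $k$-uniform hypergraph of maximum degree at most $c^k$.
  We prove this conjecture. More generally, if edges have at most $k$
  vertices and degrees are at most $d$, then Breaker can keep Maker's
  lead on every edge at $O(\sqrt{k\log (kd)})$, whatever the size of
  the board. This also shows that the correct constant in Beck's degree
  game on regular graphs is $1/2$. The strategy measures a family of
  overlapping threats by the logarithm of a weighted count of
  independent sets, and repeats this measurement at every scale.
\end{abstract}

\subsubsection*{keywords}
positional games; Neighborhood Conjecture; degree game; Lov\'asz local lemma; independent sets; sizing functions.

\section{Introduction}\label{intro}

Deciding who wins a Maker--Breaker game is a central problem in the
theory of positional games. Two players alternately claim vertices of a
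$k$-uniform hypergraph. Maker tries to claim a whole edge, and Breaker
tries to stop her. The classical tool is the potential strategy
of~\citet{ES1973}, with which Breaker wins whenever there are fewer than
$2^{k-1}$ edges. Related potentials hold Maker's lead on each of $m$ edges
to $O(\sqrt{k\log (2m)})$~\citep{Szekely1984,AKSS2005}.

A second tool is pairing~\citep{HJ1963}. If every vertex lies in at most
$k/2$ edges, then Hall's theorem gives each edge a private pair of
vertices, and Breaker answers inside the pair. This works on boards of
any size.

Neither tool applies when the board is very large and the degree is well
above $k$. For the corresponding colouring problem the size of the
board is irrelevant, since the local lemma~\citep{EL1975} gives a proper
two-colouring whenever the degrees are at most $2^{k-3}/k$. Beck asked
for a game version of this fact. His Neighborhood Conjecture
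\citep[Open Problem~9.1]{Beck2008} comes in several strengths. The
strongest, which allows an edge to meet almost $2^{k-1}$ others, was
disproved by~\citet{Gebauer2012}, and Maker can win on some hypergraphs of
degree $O(2^k/k)$~\citep{Gebauer2012,GST2016}. The form that has since
carried the name~\citep{HKSS2014} is the question of this paper: is there
a constant $c>1$ such that, for large $k$, Breaker wins whenever the
maximum degree is at most $c^k$? As far as we know, the best general
result is still the pairing bound $k/2$.

The same obstacle appears in the degree game, in which the players claim
edges of a $\delta$-regular graph and Breaker wants a large share of the
edges at every vertex. Pairing gives him about $\delta/4$. Potentials give
him $(1/2-o(1))\delta$ when the number of vertices is subexponential in
$\delta$. \citet{Beck2008} asked whether $1/4$ can be replaced by any
larger constant for all regular graphs of large degree; see
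also~\citet{HKSS2014}.

The closest earlier method is the decomposition into a big game and small
games of~\citet{Beck2008}, a relative of his algorithmic local
lemma~\citep{Beck1991}. A global potential keeps the dangerous edges
scattered, and these edges are then defended locally. The method greatly
relaxes the bound on the number of edges, but does not remove it. We keep
its principle of scattering and local defence. We also borrow the idea of
an unbounded hierarchy of increasingly sparse faults from~\citet{Gacs1986}.
Our rule for dividing the board is inspired by constructions of covers of
bounded multiplicity in coarse geometry~\citep{BD2008}.

A similar quantity to ours appears in multiple testing. \citet{OKG2026} count the
discoveries in a family of overlapping sets by a \emph{sizing function},
defined through the logarithm of a number of independent sets, and they
divide credit between subfamilies by taking increments of this function.
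We count overlapping threats by a function of similar form, and divide the increments
among local defenders at all scales. This gives a bound on Maker's lead
that depends only on the edge size and the degree
(Theorem~\ref{main}). It answers both of Beck's questions
(Corollaries~\ref{nbhd} and~\ref{degreegame}). The proof of the theorem
is self-contained.

\section{Positional Games on a Hypergraph}\label{games}

Let $G=(X,E)$ be a finite hypergraph with non-empty edges. The
\emph{degree} of a vertex is the number of edges containing it.
Logarithms are natural unless a base is shown.

\begin{definition}
  In the {\em Maker--Breaker game} on $G$, the players alternately claim
  one unclaimed vertex, Maker first, until none is left. Breaker {\em wins}
  if his vertices meet every edge. At any moment, the {\em lead} on an
  edge $e$ is the number of Maker's vertices in $e$ minus the number of
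  Breaker's.
\end{definition}

For upper bounds on the lead we may allow Breaker to pass. In place of a
pass he claims an arbitrary vertex and continues to treat it as unclaimed.
If his strategy later asks for that vertex, he records it as claimed and
takes another arbitrary one. The true lead is then at most the recorded
lead. Vertices recorded as unclaimed are called \emph{free}.

For a family $\mathcal R$ of subsets of $X$, \citet{OKG2026} use the size
$|X|-\log_2|IS(X,\mathcal R)|$, where $IS$ denotes the collection of
independent sets. This is additive over disjoint members of $\mathcal R$
and discounts members that overlap. We need a weighted quantity with the
same two features. We obtain it by counting independent sets in the graph
that records which threats are close to each other.

\begin{definition}\label{sizing}
  Let $\Gamma$ be a finite graph with a real number $a_y$ at each vertex
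  $y$, and let $\gamma>0$. The {\em size} of $(\Gamma,a)$ is
  \[
  \sigma_\gamma(\Gamma,a)=\frac1\gamma\log\sum_{I\in IS(\Gamma)}
  \exp\Big(\gamma\sum_{y\in I}a_y\Big).
  \]
  The associated {\em Gibbs distribution} gives each independent set $I$,
  including the empty set, probability proportional to its term in the sum.
\end{definition}

If $\Gamma$ has no edges, the size is the sum of the sizes of its vertices.
If $\Gamma$ is complete, the size is a smoothed maximum, so many
overlapping threats count for little more than one. Keeping a single term
of the sum, or extending the sum to all subsets, gives
\begin{equation}\label{sandwich}
  \sum_{y\in I}a_y\leqslant\sigma_\gamma(\Gamma,a)\leqslant
  \frac1\gamma\sum_y e^{\gamma a_y}
  \qquad\text{for every }I\in IS(\Gamma).
\end{equation}

The strategy uses this quantity as follows. Each ball has a size, which
measures the threats at the next smaller scale inside it. When too much
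growth of this size has gone unanswered, an \emph{alarm} is raised. The
alarm takes over the nearby vertices and answers Maker's moves there
greedily, in the manner of Erd\H os and Selfridge. Each increment of a size
is either charged to an alarm of the same scale or passed up to the next
scale.

Two things must be checked. First, few alarms of one scale should lie close
together. This follows from~\eqref{sandwich} at the next scale. Second, a
move answered by one alarm may create a good move for Maker in the
territory of another, so the other alarm must be compensated. Territories
are drawn so that, for each scale, a ball meets only boundedly many
territories of that scale or larger. The total compensation is then a
convergent geometric series, regardless of the number of scales.

\section{Sizing Function, Alarms and Ownership, and the Strategy}\label{strategy}

\subsection{Notation and the Sizing Function}

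Suppose that edges have at most $k$ vertices and degrees are at most $d$,
where $k\geqslant3$ and $d\geqslant1$. Put $\Delta=kd$. Join two vertices if
they lie in a common edge, and let $\dist$ be the resulting graph distance.
For an integer $r\geqslant 0$, the closed ball $B(v,r)$ has at most
$\Delta^r$ vertices. Fix
\[
N=256,\qquad K=24N+4=6148,\qquad 0<\lambda\leqslant 1/K,
\]
and for $b=0,1,2,\ldots$ define
\[
R_b=32^b,\qquad \gamma_b=2^{-b}\lambda,\qquad
T_b=\frac{12NR_b\log\Delta}{\gamma_b}.
\]
Thus $T_{b+1}=64T_b$ and $\sum_{b\geqslant1}\gamma_b=\lambda$.

The \emph{nodes} of level $0$ are the edges of $G$, each located at an
arbitrary fixed vertex of that edge. For each $b\geqslant1$ there is one node of
level $b$ located at each vertex. Distances involving nodes refer to their
locations. Every node $x$ has a real \emph{score} $P_x$, initially $0$.
During the game some nodes of positive level are declared \emph{alarms},
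one at a time. An alarm remains an alarm, and its score never changes again.

Let $x$ have level $b\geqslant1$. Its \emph{children} are the nodes of level
$b-1$ within distance $R_b/2$ of $x$. There are at most
$d\Delta^{R_b/2}\leqslant\Delta^{R_b}$ of them. Let $\Gamma_x$ be the graph
in which two distinct children are adjacent if their distance is at most
$2R_{b-1}$. The \emph{size} of $x$ is
\[
\sigma_x=\sigma_{\gamma_b}(\Gamma_x,a),\qquad
\text{where }a_y=P_y-T_{b-1}/2,
\]
and $\mu_x$ denotes the associated Gibbs distribution. Since
$\gamma_bT_{b-1}/2=24R_b\log\Delta$, inequality~\eqref{sandwich} gives
\begin{equation}\label{initial}
  \sigma_x\leqslant1/\gamma_b\qquad\text{at the start of the game.}
\end{equation}

The \emph{weight} of a vertex $v$ at a node is defined by recursion on the
level. For an edge $e$, put $w_e(v)=\ind\{v\in e\}$. For a node $x$ of
positive level, put
\begin{equation}\label{weight}
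  W_v(I)=\sum_{\substack{y\in I\\ y\text{ not an alarm}}}w_y(v)
  \quad\text{for }I\in IS(\Gamma_x),\qquad
  w_x(v)=\E_{\mu_x}W_v .
\end{equation}
For $x$ of level $b$ we have
\begin{equation}\label{support}
  0\leqslant w_x(v)\leqslant1,\qquad
  w_x(v)=0\text{ unless }v\in B(x,R_b).
\end{equation}
Indeed, this is clear at level $0$. If it holds at level $b-1$, then two
children at which $v$ has positive weight are adjacent in $\Gamma_x$, so
$0\leqslant W_v\leqslant1$. Also $W_v$ vanishes identically unless
$\dist(x,v)\leqslant R_b/2+R_{b-1}\leqslant R_b$.

\subsection{Alarms and Ownership}

An alarm $z$ of level $\lev(z)=b$ keeps an \emph{account} $L_{z,x}$ for each
node $x$ of level $b$ within distance $8R_b$ of $z$. The accounts are $0$
when the alarm is raised. Let $\nu_z$ be the distribution on these nodes
proportional to $\exp(\gamma_bL_{z,x})$, and put
\[
\Phi_z=\frac1{\gamma_b}\log\sum_x\exp(\gamma_bL_{z,x}),\qquad
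g_z(v)=\sum_x\nu_z(x)\,w_x(v)\in[0,1].
\]
Sizes, weights, $\Phi_z$ and $g_z$ are always computed from the current
scores, alarms and accounts.

\begin{definition}[Ownership]\label{owner}
  Given a vertex $v$, free or not, set $v_1=v$. For $b=1,2,\ldots$ apply
  the first of the following rules that is available.
  \begin{enumerate}[(1)]
  \item If an alarm of level $b$ lies within $4R_b$ of $v_b$, then the
    oldest such alarm is the {\em owner} of $v$, and the process stops.
  \item If an alarm of level $b$ lies within $10R_b$ of $v_b$, then
    $v_{b+1}$ is the location of the oldest such alarm. We say that $v$ is
    {\em routed} to that alarm.
  \item Set $v_{b+1}=v_b$.
  \end{enumerate}
  If the process never stops, then $v$ has no owner.
\end{definition}

Whenever $v_b$ is defined, we have
\begin{equation}\label{drift}
  \dist(v,v_b)\leqslant10(R_1+\cdots+R_{b-1})\leqslant R_b.
\end{equation}
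We say that an alarm $z$ is \emph{$j$-close} to $v$ if
$1\leqslant j\leqslant\lev(z)$ and $z$ owns a vertex of $B(v,2R_j)$. The
alarms are \emph{sparse} if, for every $b\geqslant1$, every ball of radius
$13R_b$ contains at most $N$ alarms of level $b$.

\subsection{Dividing the Increments}

Scores and accounts change only through the operation $\Update(v,\chi,s)$.
Here $v$ is a vertex, $\chi\in\{+1,-1\}$ is a sign, and $s\geqslant0$ is a
starting level. Let $h$ be the level of the owner of $v$, with $h=\infty$ if
there is no owner. The operation is only used when $h>s$.

For each alarm $z$, let $\chi_z=\chi$ if $z$ owns $v$, and $\chi_z=0$
otherwise. Define its compensation $\kappa_z$ and its net charge $\ell_z$ by
\[
\kappa_z=12\sum_{j:\ z\text{ is }j\text{-close to }v}\gamma_j,\qquad
\ell_z=\chi_z-\kappa_z .
\]
For $b\geqslant s$, define the amount passed up from level $b$ by
\[
p_b=\chi\ind\{h>b\}-\sum_{z:\,\lev(z)>b}\kappa_z-4\sum_{j>b}\gamma_j .
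\]
The operation makes the following changes simultaneously, using the weights
as they were beforehand:
\begin{align*}
  P_x&\leftarrow P_x+p_b\,w_x(v)
  &&\text{for every non-alarm node $x$ of level $b\geqslant s$},\\
  L_{z,x}&\leftarrow L_{z,x}+\ell_z\,w_x(v)
  &&\text{for every account of every alarm $z$ with $\lev(z)>s$}.
\end{align*}
The coefficients are chosen so that
\begin{equation}\label{conserve}
  p_{b-1}+4\gamma_b=p_b+\sum_{z:\,\lev(z)=b}\ell_z\qquad\text{for }b>s.
\end{equation}

\subsection{The Hypergraph Sizing Strategy}

Breaker's strategy is as follows.
\begin{description}
\item[Inputs:] The hypergraph $G$ and the parameter $\lambda$. At the start
  all scores are $0$ and there are no alarms. Each round has three steps.

\item[1.] Maker claims a vertex $v$. Perform $\Update(v,+1,0)$.

\item[2.] If $v$ has an owner $z$, and $z$ owns a free vertex, then Breaker
  claims such a vertex $u$ with $g_z(u)$ as large as possible and performs
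  $\Update(u,-1,0)$. Otherwise he passes.

\item[3.] While some node $z$ of some level $b\geqslant1$ has
  $P_z\geqslant T_b$ and has no alarm of level $b$ within distance $2R_b$, do
  the following. Declare $z$ an alarm. If another alarm $z^+$ thereby
  becomes the owner of free vertices that it did not own before, choose
  $u^*$ among these vertices with $g_{z^+}(u^*)$ as large as possible, and
  perform $\Update(u^*,-1,b)$. No vertex is claimed in this step.
\end{description}

Lemma~\ref{geometry}(d) below shows that there is at most one such $z^+$,
and that its level exceeds $b$. Since $p_b\leqslant\chi\ind\{h>b\}$, a score
can increase only in Step~1, and then by at most $1$. Alarms therefore occur
only at the finitely many levels with $T_b\leqslant|X|$, so Step~3
terminates. By construction, alarms of level $b$ have score at least $T_b$
and are pairwise more than $2R_b$ apart.

\section{Lead Control for the Hypergraph Sizing Strategy}\label{control}

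In this section we prove the following bound.

\begin{theorem}\label{main}
  Let $G$ be a finite hypergraph whose edges have at most $k$ vertices and
  whose degrees are at most $d$, where $k\geqslant3$ and $d\geqslant1$. Then
  Breaker, moving second, can ensure that at every moment the lead on every
  edge is at most
  \[
  10^5\sqrt{k\log(kd)}.
  \]
\end{theorem}

We begin with the geometry. Part~(c) of the first lemma is the reason for
the routing rule. Its bound covers all levels from $j$ upwards together.

\begin{lemma}[Ownership]\label{geometry}\leavevmode
  \begin{enumerate}[(a)]
  \item An alarm of level $b$ owns only vertices within $5R_b$ of it.
  \item If a node $x$ of level $b$ is within $2R_b$ of an alarm of level $b$,
    then every vertex of $B(x,R_b)$ has an owner of level at most $b$.
  \item If the alarms are sparse, then for every vertex $v$ and every
    $j\geqslant1$, at most $2N$ alarms are $j$-close to $v$.
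  \item When an alarm $z$ of level $b$ is raised, at most one other alarm
    gains vertices. Its level exceeds $b$, and the vertices it gains are
    within $11R_b$ of $z$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Part~(a) follows from~\eqref{drift}. For~(b), suppose that $v\in B(x,R_b)$
has no owner of level below $b$. Then $v_b$ is within $R_b+R_b+2R_b$ of the
given alarm, so rule~(1) applies at level $b$.

For~(c), let $U$ be the set of vertices of $B(v,2R_j)$ that have an owner of
level at least $j$. We may assume that $U$ is not empty. Let $z$ have the
least level among the owners of vertices of $U$, and call this level $b$.
For each $u\in U$ the point $u_b$ is defined, and by~\eqref{drift} it lies
within $2R_j+R_b\leqslant3R_b$ of $v$. The alarm $z$ is within $4R_b$ of one
of these points, so it is within $10R_b$ of all of them. Hence, at level $b$,
every $u\in U$ is either owned by or routed to an alarm of level $b$, and
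this alarm lies in $B(v,13R_b)$. There are at most $N$ such alarms. Vertices
routed to the same alarm have the same owner, so the vertices of $U$ have at
most $2N$ owners in all.

For~(d), the new alarm does not affect Definition~\ref{owner} below level
$b$. It changes the outcome at level $b$ only for vertices that are now owned
by $z$ or routed to $z$. The latter are within $11R_b$ of $z$
by~\eqref{drift}. They all continue from the location of $z$ at level $b+1$,
so either none of them has an owner, or they have a common owner of level
greater than $b$.
\end{proof}

The next lemma is the usual estimate for exponential weights.

\begin{lemma}[Tilting]\label{tilt}
  Let $W$ and $f$ be functions from a finite probability space to $[0,1]$.
  Let $|p|\leqslant2$ and $0<\gamma\leqslant1/4$, and let $\E'$ denote
  expectation after reweighting the probabilities by $e^{\gamma pW}$ and
  normalizing. Then
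  \[
  \frac1\gamma\log\E e^{\gamma pW}\leqslant(p+4\gamma)\E W,\qquad
  \E'f\leqslant\E f+4\gamma\E W.
  \]
\end{lemma}

\begin{proof}
For $|t|\leqslant1/2$ we have $e^{tW}\leqslant1+(t+t^2)W$. Taking
$t=\gamma p$ gives the first inequality. Let $\E_t$ denote expectation after
reweighting by $e^{tW}$. For $|t|\leqslant1/2$,
\[
\Big|\frac{d}{dt}\E_tf\Big|=\big|\E_t[W(f-\E_tf)]\big|
\leqslant\E_tW\leqslant e^{|t|}\E W\leqslant2\E W.
\]
Integrating between $0$ and $\gamma p$ gives the second inequality.
\end{proof}

We now describe the effect of one update. Primes denote values after the
update, and unprimed quantities are those before it.

\begin{lemma}[One update]\label{update}
  Suppose that the alarms are sparse and that $\Update(v,\chi,s)$ is
  performed, with $h>s$.
  \begin{enumerate}[(a)]
  \item For $b\geqslant s$ we have
    $\chi\ind\{h>b\}-K\lambda\leqslant p_b\leqslant\chi\ind\{h>b\}$.
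    All the numbers $p_b$ and $\ell_z$ lie in $[-2,2]$.
  \item For every node $x$ of level greater than $s$, the quantity
    $\sigma_x-P_x-\sum_zL_{z,x}$ does not increase. The sum is over the
    alarms that keep an account for $x$.
  \item For every alarm $z$ we have $\Phi_z'\leqslant\Phi_z+\chi_zg_z(v)$,
    and for every vertex $u$ owned by $z$,
    \[
    \Phi_z'+g_z'(u)\leqslant\Phi_z+g_z(u)+\chi_zg_z(v).
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{geometry}(c),
\[
\sum_z\kappa_z\leqslant12\cdot2N\sum_{j\geqslant1}\gamma_j=24N\lambda .
\]
Since $K=24N+4$ and $K\lambda\leqslant1$, this proves~(a).

For~(b), let $x$ have level $b>s$. The update multiplies the term of each
$I\in IS(\Gamma_x)$ by $\exp(\gamma_bp_{b-1}W_v(I))$. By Lemma~\ref{tilt}
and~\eqref{conserve},
\begin{equation}\label{increment}
  \sigma_x'-\sigma_x\leqslant(p_{b-1}+4\gamma_b)w_x(v)
  =p_bw_x(v)+\sum_{z:\,\lev(z)=b}\ell_zw_x(v).
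\end{equation}
If $w_x(v)=0$ there is nothing more to prove, so suppose that $w_x(v)>0$.
Then $v\in B(x,R_b)$. An alarm $z$ of level $b$ with $\ell_z\ne0$ is
$b$-close to $v$. By Lemma~\ref{geometry}(a) it is within $7R_b$ of $v$,
hence within $8R_b$ of $x$, and so it keeps an account for $x$. The last sum
in~\eqref{increment} is therefore the change in $\sum_zL_{z,x}$. If $x$ is
not an alarm, then $p_bw_x(v)=P_x'-P_x$. If $x$ is an alarm, then
$h\leqslant b$ by Lemma~\ref{geometry}(b), and so
$p_bw_x(v)\leqslant0=P_x'-P_x$. This proves~(b).

For~(c) we first bound the growth of the weights. Fix a vertex $u$, and put
\[
\theta_b=4\sum_{\substack{1\leqslant j\leqslant b\\
\dist(u,v)\leqslant2R_j}}\gamma_j .
\]
We claim that for every node $x$ of level $b$,
\begin{equation}\label{stable}
  w_x'(u)\leqslant w_x(u)+\theta_bw_x(v).
\end{equation}
Weights at level $b$ depend only on scores below level $b$, so they are
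unchanged if $b\leqslant s$. Let $b>s$, and assume~\eqref{stable} at level
$b-1$. Then
\[
\E_{\mu_x}W_u'\leqslant w_x(u)+\theta_{b-1}w_x(v).
\]
If $\dist(u,v)\leqslant2R_b$, Lemma~\ref{tilt} with $f=W_u'$ gives
$w_x'(u)\leqslant\E_{\mu_x}W_u'+4\gamma_bw_x(v)$, which
proves~\eqref{stable}. Otherwise $B(x,R_b)$ omits $u$ or $v$. If it omits
$u$, then $w_x'(u)=0$. If it omits $v$, then $W_v$ vanishes identically, so
$\mu_x'=\mu_x$ and $w_x'(u)=\E_{\mu_x}W_u'\leqslant w_x(u)$. This proves the
claim.

Now let $z$ be an alarm of level $b$. If $b\leqslant s$, then $\Phi_z$ and
$g_z$ are unchanged and $\chi_z=0$, so (c) holds. Suppose that $b>s$. When
$z$ owns $u$, it is $j$-close to $v$ for every $j$ in the sum defining
$\theta_b$, so $\theta_b\leqslant\kappa_z/3$.

If $z$ is not $b$-close to $v$, then $\kappa_z=\chi_z=0$. Its accounts are
unchanged, and~\eqref{stable} gives $g_z'(u)\leqslant g_z(u)$ for every $u$
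that it owns. If $z$ is $b$-close to $v$, then
$4\gamma_b\leqslant\kappa_z/3$. Apply Lemma~\ref{tilt} to $\nu_z$, with
$W(x)=w_x(v)$, $f(x)=w_x'(u)$ and $p=\ell_z$. Together with~\eqref{stable},
this gives
\begin{align*}
  \Phi_z'-\Phi_z&\leqslant(\chi_z-\kappa_z+4\gamma_b)g_z(v)
  \leqslant\big(\chi_z-\tfrac23\kappa_z\big)g_z(v),\\
  g_z'(u)-g_z(u)&\leqslant(\theta_b+4\gamma_b)g_z(v)
  \leqslant\tfrac23\kappa_zg_z(v)\qquad\text{if $z$ owns $u$}.
\end{align*}
These two inequalities prove~(c).
\end{proof}

\begin{lemma}[Bounded accounts]\label{accounts}
  Suppose that Breaker follows the strategy, and that the alarms have been
  sparse at every update so far. Then every account of every alarm $z$ of
  level $b$ satisfies
  \[
  L_{z,x}\leqslant\Phi_z\leqslant\frac{8R_b\log\Delta}{\gamma_b}+1 .
  \]
\end{lemma}

\begin{proof}
The first inequality follows from the definition of $\Phi_z$. Let $m_z$ be
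the largest value of $g_z$ on a free vertex owned by $z$, or $0$ if there is
no such vertex, and put $\Psi_z=\Phi_z+m_z$. When $z$ is raised it has at
most $\Delta^{8R_b}$ accounts, all zero, so $\Psi_z$ is at most the stated
bound. By Lemma~\ref{update}(c), an update at a vertex not owned by $z$ does
not increase $\Psi_z$. Two kinds of event remain.

Suppose that Maker claims a vertex $v$ owned by $z$, and let $\psi$ be the
value of $\Psi_z$ before her move. Since $v$ was free,
$g_z(v)\leqslant m_z$, so Lemma~\ref{update}(c) shows that
$\Phi_z\leqslant\psi$ after Step~1. If $z$ now owns no free vertex, then
$\Psi_z=\Phi_z\leqslant\psi$. Otherwise Breaker claims a maximizer $u$. For
his update, Lemma~\ref{update}(c) gives $\Phi_z'\leqslant\Phi_z\leqslant\psi$ and
\[
\Phi_z'+g_z'(\tilde u)\leqslant\Phi_z+g_z(\tilde u)-g_z(u)
\leqslant\Phi_z\leqslant\psi
\]
for every free $\tilde u$ owned by $z$. Thus $\Phi_z\leqslant\psi$ throughout
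Steps~1 and~2, and $\Psi_z\leqslant\psi$ after them.

Suppose next that another alarm is raised, and again let $\psi$ be the
previous value of $\Psi_z$. No score or existing account changes, so
$\Phi_z$, $\nu_z$ and all Gibbs distributions are unchanged. Some terms
disappear from~\eqref{weight}, so no weight increases, and neither does
$g_z$. If $z$ gains no free vertices, then $\Psi_z\leqslant\psi$. Otherwise
the strategy performs an update with $\chi=-1$ at a maximizer $u^*$ among the
free vertices gained by $z$. By Lemma~\ref{update}(c), we have
$\Phi_z'\leqslant\Phi_z\leqslant\psi$ and
\[
\Phi_z'+g_z'(u)\leqslant\Phi_z+g_z(u)-g_z(u^*)
\]
for every free $u$ owned by $z$. The right-hand side is at most $\Phi_z$ if
$u$ was just gained, and at most $\psi$ otherwise. Hence
$\Phi_z\leqslant\psi$ throughout, and $\Psi_z\leqslant\psi$ afterwards.
\end{proof}

Sparseness at a level bounds the sizes at that level, and these sizes give
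sparseness one level lower. There is no top level, so we argue by induction
on time.

\begin{lemma}[Bounded sizes]\label{sizes}
  If Breaker follows the strategy, then at all times the alarms are sparse,
  and $\sigma_x\leqslant2T_b$ for every node $x$ of every level $b\geqslant1$.
\end{lemma}

\begin{proof}
We use induction on the number of operations, where an operation is an
update or the raising of an alarm. At the start there are no alarms, and the
bound on the sizes follows from~\eqref{initial}.

Suppose that the last operation raised an alarm. This changes no size, so the
bound on the sizes still holds. Let a ball $B(v,13R_b)$ contain $n$ alarms of
level $b$, and let $x$ be the node of level $b+1$ at $v$. Since
$13R_b\leqslant R_{b+1}/2$, these alarms are children of $x$. They are
pairwise more than $2R_b$ apart, so they form an independent set of
$\Gamma_x$. Each has score at least $T_b$, so~\eqref{sandwich} gives
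\[
nT_b/2\leqslant\sigma_x\leqslant2T_{b+1}=128T_b .
\]
Hence $n\leqslant256=N$, and the alarms are sparse.

Suppose that the last operation was an update. The alarms are then still
sparse, and they were sparse at every update so far, including this one. Fix
a node $x$ of level $b\geqslant1$. We first show that
\begin{equation}\label{score}
  P_x\leqslant T_b+1 .
\end{equation}
The score increases only in Step~1, and by at most $1$. If
$P_x\geqslant T_b$ at the beginning of a round, then the preceding Step~3 has
left an alarm of level $b$ within $2R_b$ of $x$. By
Lemma~\ref{geometry}(b), Maker's vertex $v$ then has either $w_x(v)=0$, or
$h\leqslant b$ and hence $p_b\leqslant0$. So $P_x$ does not increase in that
round. This proves~\eqref{score}.

Next consider $\sigma_x-P_x-\sum_zL_{z,x}$. It starts at no more than
$1/\gamma_b$, and it is unaffected by the raising of an alarm. Updates with
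$s<b$ do not increase it, by Lemma~\ref{update}(b), and updates with $s>b$
do not change it. An update at $u^*$ with $s=b$ leaves $\sigma_x$ and the
accounts for $x$ unchanged, and lowers $P_x$ by at most $2w_x(u^*)$. Each
such update follows the raising of a different alarm of level $b$. If
$w_x(u^*)>0$, that alarm is within $12R_b$ of $x$ by
Lemma~\ref{geometry}(d). By sparseness this has happened at most $N$ times.
Therefore
\[
\sigma_x\leqslant P_x+\sum_zL_{z,x}+\frac1{\gamma_b}+2N .
\]
At most $N$ alarms keep an account for $x$, again by sparseness. Put
$Q=R_b\log\Delta/\gamma_b$, so that $Q\geqslant1/\gamma_b\geqslant1$ and
$T_b=12NQ$. By~\eqref{score} and Lemma~\ref{accounts},
\[
\sigma_x\leqslant T_b+1+N(8Q+1)+Q+2N\leqslant T_b+(11N+2)Q\leqslant2T_b .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\lambda=8\sqrt{(\log\Delta)/k}$. If $\lambda>1/K$, then
$10^5\sqrt{k\log\Delta}>10^5k/(8K)>k$, and there is nothing to prove.
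Otherwise let Breaker follow the strategy with this $\lambda$, and fix an
edge $e$.

The score $P_e$ changes only in Steps~1 and~2, when a vertex of $e$ is
claimed. By Lemma~\ref{update}(a) it then changes by at least
$\chi-K\lambda$, while the lead changes by $\chi$. So the lead on $e$ is at
most $P_e+K\lambda k$.

Let $x$ be the node of level $1$ at the location of $e$. Then $\{e\}$ is an
independent set of $\Gamma_x$, so~\eqref{sandwich} and Lemma~\ref{sizes} give
$P_e-T_0/2\leqslant\sigma_x\leqslant2T_1=128T_0$. Since
$T_0=3072(\log\Delta)/\lambda$, the lead on $e$ is at most
\[
394752\,\frac{\log\Delta}{\lambda}+6148\,\lambda k
=98528\sqrt{k\log\Delta}. \qedhere
\]
\end{proof}

A bound on the lead that is smaller than the edge size is a win for Breaker.
This gives the Neighborhood Conjecture.

\begin{corollary}\label{nbhd}
  Let $k\geqslant3$. Suppose that every edge of a finite hypergraph has at
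  least $k$ vertices, and that the maximum degree is less than
  $k^{-1}\exp(10^{-10}k)$. Then Breaker wins as second player. In particular,
  for all sufficiently large $k$, he wins on every $k$-uniform hypergraph of
  maximum degree at most $(1+10^{-11})^k$.
\end{corollary}

\begin{proof}
Replace each edge by a subset of exactly $k$ vertices. This does not increase
any degree. By Theorem~\ref{main}, Breaker can keep the lead on each of these
subsets below $k$, so Maker never claims all of one.
\end{proof}

If each edge meets at most $D$ others, then the maximum degree is at most
$D+1$. The corollary therefore also holds with an exponential bound on
neighborhood sizes in place of degrees.

\section{Sharpness of the Bound}\label{sharp}

The order of the bound in Theorem~\ref{main} cannot be improved when $d$ is at
least $k^4$. This follows from the standard random construction in
discrepancy theory.

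\begin{proposition}\label{lower}
  Let $0\leqslant t\leqslant k$ with $t\equiv k\pmod2$, and let
  $d\geqslant2k(k+1)^2e^{2t^2/k}$ be an integer. There is a $k$-uniform
  hypergraph of maximum degree at most $d$ on which every play ends with lead
  $t$ on some edge.
\end{proposition}

\begin{proof}
Take $2k$ vertices and $d$ independent uniformly random $k$-subsets as edges.
Put $j=(k+t)/2$. A random edge meets a fixed $k$-set in exactly $j$ vertices
with probability
\[
\binom kj^2\Big/\binom{2k}k\geqslant\Big(2^{-k}\binom kj\Big)^2
\geqslant(k+1)^{-2}e^{-2t^2/k}\geqslant\frac{2k}d .
\]
Here we used the bound $2^{-k}\binom kj\geqslant(k+1)^{-1}e^{-kJ}$, where
$J\leqslant(2j/k-1)^2$ is the relative entropy of a coin of bias $j/k$ with
respect to a fair coin. The probability that some $k$-set meets no edge in
exactly $j$ vertices is therefore at most $4^ke^{-2k}<1$. Fix an outcome in
which this does not happen. Maker ends with $k$ vertices, so some edge has
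lead $2j-k=t$.
\end{proof}

For large $k$ and $k^4\leqslant d\leqslant2^k$, we may take $t$ within $2$ of
$\sqrt{(k\log d)/10}$. This matches Theorem~\ref{main} up to a constant factor.

\section{Case Study}\label{casestudy}

We return to the degree game, in which the players alternately claim edges of
a graph. The board is now the edge set of the graph, and the winning sets are
stars. Each element of the board lies in at most two stars, so this is the
case $d=2$.

\begin{corollary}\label{degreegame}
  In every finite graph of minimum degree at least $\delta\geqslant3$, the
  second player can claim at least
  \[
  \frac\delta2-5\cdot10^4\sqrt{\delta\log(2\delta)}
  \]
  edges at every vertex.
\end{corollary}

\begin{proof}
Choose $\delta$ of the edges at each vertex, and apply Theorem~\ref{main} to
these sets, with $k=\delta$ and $d=2$. If the final lead on one of them is
$t$, then the second player holds $(\delta-t)/2$ of its elements.
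\end{proof}

On a $\delta$-regular graph the second player receives at most half of all the
edges, so he cannot have more than $\delta/2$ at every vertex. The largest
minimum degree that he can guarantee is therefore $(1/2-o(1))\delta$ as
$\delta\to\infty$, uniformly over all finite $\delta$-regular graphs. Thus the
constant $1/4$ given by pairing can be replaced by any constant below $1/2$,
and by none above it.

\section{Conclusion}\label{conclusion}

We have shown that Breaker's ability to balance a positional game is governed
by a local condition, as the existence of a good colouring is in the local
lemma. A sizing function based on independent sets, resembling that
of~\citet{OKG2026}, plays two roles in the proof. Its value limits the number
of separated alarms in a ball, and its increments can be divided among
defenders working at different scales. The routing rule keeps the cost of
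this division bounded.

We have made no attempt to optimize the constants, and the base in
Corollary~\ref{nbhd} is very close to $1$. The constructions
of~\citet{Gebauer2012} show that it cannot reach $2$. Our argument does not
decide whether every base below $2$ is admissible, because it needs the
weights to change slowly, whereas the Erd\H os--Selfridge weights double at
each move. It also leaves open whether the factor $\sqrt{\log(2\delta)}$ in
Corollary~\ref{degreegame} is needed.

\end{document}
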